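\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{construction}[proposition]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathrm{K}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\GL}{\mathrm{GL}}
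\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Spl}{\mathrm{Spl}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\title{Arithmetic manifolds and Lichtenbaum's conjecture for non-abelian number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lichtenbaum's conjecture expresses the leading coefficient of a Dedekind zeta function $\zeta_F(s)$ at $s=1-n$ through orders of algebraic $\K$-groups and a regulator. For an odd prime $p$, we prove its $p$-part for all $n\ge2$ and all number fields $F$ such that $[F(\mu_p):F]\le2$ and $F(\mu_{p^\infty})$ has a single prime above $p$. There is no condition on the Galois group of $F$. For an arbitrary number field with a complex place and any odd unramified prime $p$, we prove the predicted upper bound for the $p$-part of $\K_2(\Ocal_F)$, and the $p$-part of the product of the conjectured formulae over $2\le n\le p-1$.

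In place of cyclotomic or elliptic elements we use the fundamental class of the locally symmetric space of $\GL_N$ over $F$. We deform this class at auxiliary primes so that it behaves like a Kolyvagin system. We then show that the deformation is primitive by localization in equivariant cohomology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field with ring of integers $\Ocal$. The class number formula describes the leading coefficient of $\zeta_F(s)$ at $s=0$ through $\K_0(\Ocal)$ and $\K_1(\Ocal)$. In 1973, Lichtenbaum \cite{Li} conjectured that the higher $\K$-groups play the same role at the negative integers. In its modern form, the conjecture says that, up to a power of $2$,
\begin{equation}\label{eq:Li}
\zeta_F^*(1-n)=\pm\frac{\#\K_{2n-2}(\Ocal)}{\#\K_{2n-1}(\Ocal)_{\mathrm{tors}}}\cdot\Reg_n,\qquad n\ge2,
\end{equation}
where $\Reg_n$ is the Beilinson regulator. By a theorem of Borel \cite{Bo,BG}, the quotient of the two sides is rational. For an odd prime $p$ we may therefore put
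\[
\delta_n=\ord_p\left(\frac{\zeta_F^*(1-n)}{\Reg_n}\cdot\frac{\#\K_{2n-1}(\Ocal)_{\mathrm{tors}}}{\#\K_{2n-2}(\Ocal)}\right).
\]
The \textbf{$p$-part of Lichtenbaum's conjecture} is the statement $\delta_n=0$.

The Rost--Voevodsky theorem translates this into a statement about \'etale cohomology, and Iwasawa theory has proved that statement in two situations. In the first, $F$ is totally real and $n$ is even, so that there is no regulator. In the second, $F$ is abelian over $\Q$ or over an imaginary quadratic field, so that one has an Euler system of explicit elements. For a general field no such elements are known.

Elmanto and Zhang \cite{EZ} have extended \eqref{eq:Li} to Artin $L$-functions by means of equivariant $\K$-theory. For number fields their theorem treats the first situation. They conjecture a formula for all number fields, and propose to deduce it from \eqref{eq:Li} for the intermediate fields of a Galois extension. The present paper is about this missing input.

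\subsection{What is done in this paper}
We prove the $p$-part of \eqref{eq:Li} under hypotheses which concern only the $p$-power roots of unity.

\begin{theorem}\label{thm:A}
Let $p$ be an odd prime and $F$ a number field. Suppose that $[F(\mu_p):F]\le2$ and that $F(\mu_{p^\infty})$ has exactly one prime above $p$. Then the $p$-part of Lichtenbaum's conjecture holds for $F$ and all $n\ge2$.
\end{theorem}

The theorem applies to $F_0(\mu_p)$ for every number field $F_0$ in which $p$ is inert. For $p=3$ it applies to every number field in which $3$ is inert. An example is $\Q[x]/(x^5-x-1)$, which has two complex places and Galois group $\mathfrak S_5$. We deduce Theorem~\ref{thm:A} from the following result.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $F$ be a number field with at least one complex place, $p$ an odd prime, $d=[F(\mu_p):F]$ and $N\ge2$. Assume one of the following:
\begin{enumerate}
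\item[(a)] $F(\mu_{p^\infty})$ has exactly one prime above $p$;
\item[(b)] $p$ is unramified in $F$ and $N\le p-1$.
\end{enumerate}
Then $\delta_2+\dots+\delta_N\ge0$. Equality holds if $N\equiv0$ or $1\pmod d$.
\end{theorem}

Case (b) gives information at all but finitely many primes.

\begin{corollary}\label{cor:B}
Let $F$ be any number field with a complex place, and let $p$ be an odd prime unramified in $F$.
\begin{enumerate}
\item The $p$-part of $\#\K_2(\Ocal)$ divides $\#\K_3(\Ocal)_{\mathrm{tors}}\cdot\zeta_F^*(-1)/\Reg_2$ in $\Z_{(p)}$.
\item The product of the formulae \eqref{eq:Li} over $2\le n\le p-1$ holds up to a $p$-adic unit.
\item If $p$ is inert in $F$, the $p$-part of \eqref{eq:Li} holds for all $n\ge2$ with $n\equiv1\pmod{p-1}$.
\end{enumerate}
\end{corollary}

\begin{remark}[Artin $L$-functions]
Let $F'/F$ be a Galois extension such that $[F(\mu_p):F]\le2$ and $F'(\mu_{p^\infty})$ has one prime above $p$. Then Theorem~\ref{thm:A} applies to every intermediate field. For each abelian character $\chi$ of $\Gal(F'/F)$, the M\"obius inversion formula of \cite{EZ} therefore computes, up to a $p$-adic unit, the product of the leading coefficients at $1-n$ of the $L$-functions of the conjugates of $\chi$. The order of vanishing is arbitrary.
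\end{remark}

\subsection{Outline of proof}
The proof of the Main Theorem uses no Iwasawa theory. It has three steps.

\subsubsection*{Step I: A fundamental class}
Fix a prime $v\mid p$. Pairing the Steinberg module of $F$ with that of $F_v$ gives an integral homology class of a congruence subgroup of $\GL_N(\Ocal[1/v])$. We evaluate on it a product of \'etale Chern classes of weights $1,\dots,N$. By Siegel's volume formula, the resulting $p$-adic integer $J$ satisfies
\[
\ord_pJ=\ord_p(h_1\cdots h_N)+\delta_2+\dots+\delta_N .
\]
Here $h_1$ is a class number and $h_n=\#\K_{2n-2}(\Ocal)$ for $n\ge2$.

\subsubsection*{Step II: Deformation at auxiliary primes}
At a prime $q$ of norm $1$ modulo $p^k$, the group $F_q^\times$ has two independent homomorphisms to $\Z/p^k$: the valuation $o_q$ and a discrete logarithm $x_q$. We integrate over the space of apartments of $\GL_N(F_q)$ and replace $o_q$ by $a_qo_q+b_qx_q$. This deforms $J$ to a polynomial $\Phi$ in the $a_q,b_q$. The polynomial satisfies linear relations, which force it to be a constant $c\in\Z_p$ times a product of vectors of minors, modulo a high power of $p$. Specializing back gives $J\equiv c\,h_1\cdots h_N$ up to a unit. This proves the inequality.

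\subsubsection*{Step III: Localization}
If $N\equiv0,1\pmod d$, then $\GL_N(F)$ contains an elementary abelian $p$-group whose centralizer is a torus. The localization theorem computes $\Phi$ modulo $p$ on this torus, where it becomes a class number times a determinant of units. Both are prime to $p$ by the choice of the auxiliary primes. Hence $c$ is a unit.

\subsection{Related work}
For totally real $F$ and even $n$, the odd part of \eqref{eq:Li} is due to Wiles \cite{Wi}; for the prime $2$ see the recent paper of Chen \cite{Ch}. The abelian case was proved in \cite{KNF,HK,BuG}. Abelian extensions of imaginary quadratic fields are treated, at suitable primes, in \cite{JL}. Beyond the formal consequences of these results, we know of no earlier case of \eqref{eq:Li} with a non-trivial regulator, and of no general divisibility. See \cite{BJGRY,GGY} for accounts of the problem.

Our starting point is Borel's use of Tamagawa numbers \cite{Bo}. Huber and Kings \cite{HK2} expressed the hope that Tamagawa numbers of reductive groups can be related integrally to those of motives. Burns, de Jeu, Gangl, Rahm and Yasaki \cite{BJGRY} showed that the fundamental class of a Bianchi orbifold gives a subgroup of index $\#\K_2(\Ocal)$ in $\K_3$ modulo torsion. They deduce this from the abelian case of \eqref{eq:Li}, whereas we argue in the opposite direction.

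Step II draws on several earlier ideas. Calegari--Venkatesh \cite{CV} and Venkatesh \cite{Ve} relate $\K$-groups to the cohomology of arithmetic groups with auxiliary level structure. Replacing a valuation by a logarithm is familiar from Darmon's work \cite{Da}. For $N=1$ our polynomial is a form of the regulator Kolyvagin system of Mazur and Rubin \cite{MR2}, and our choice of primes follows their method \cite{MR}. Step III extends the idea behind Brown's congruences \cite{Br} between Euler characteristics of arithmetic groups and class numbers.

\subsection{Future work}
We do not prove \eqref{eq:Li} in full. Two obstacles remain. First, the fundamental class sees the weights $2,\dots,N$ together. If one knew $\delta_n\ge0$ for each $n$ separately, the Main Theorem would give $\delta_n=0$ throughout its range. Second, outside cases (a) and (b) the local groups $\H^2(F_w,\Z_p(n))$ for $w\mid p$ can contribute to $\K_{2n-2}(\Ocal)$, and auxiliary primes do not detect this contribution.

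\subsection*{Notation and convention}
Until Section~\ref{sec:proof}, we fix $F,p,N$ as in the Main Theorem.
\begin{itemize}
\item $L=F(\mu_p)$ and $F_\infty=F(\mu_{p^\infty})$.
\item $\kappa(w)$ is the residue field of a prime $w$, and $|w|$ is its size.
\item $\rho_n=r_1+r_2$ for odd $n\ge1$, and $\rho_n=r_2$ for even $n$. Thus $\rho_n\ge1$.
\item $v$ is a fixed prime of $F$ above $p$. In both cases (a) and (b), it has only one extension to $F_\infty$.
\item $t\nmid p$ is a fixed prime of $F$, of residue characteristic greater than $[F:\Q]+1$, whose Frobenius generates the procyclic group $\Gal(F_\infty/F)$. Principal congruence subgroups of level $t$ are torsion-free.
\item $\doteq$ means equality up to a power of $2$ and a power of $i=\sqrt{-1}$.
\item Cohomology of topological spaces is sheaf cohomology.
\end{itemize}

\section{Algebraic $\K$-groups and Chern classes}

\subsection{Reminders on $\K$-groups}
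For $n\ge2$ and $j=1,2$, the Dwyer--Friedlander maps
\begin{equation}\label{eq:QL}
\K_{2n-j}(\Ocal)\otimes\Z_p\longrightarrow\H^j(\Ocal[1/p],\Z_p(n))
\end{equation}
are isomorphisms, by the Rost--Voevodsky theorem. Moreover $\K_{2n-1}(\Ocal)=\K_{2n-1}(\Ocal[1/v])$. For all $n\ge1$, the group $\K_{2n-1}(\Ocal[1/v])$ has rank $\rho_n$ and $\K_{2n}(\Ocal[1/v])$ is finite. See \cite{DF} and \cite[Chapter VI]{We}. Put
\[
w_n=\#\K_{2n-1}(\Ocal)_{\mathrm{tors}},\qquad h_1=\#\Cl(\Ocal[1/v]),\qquad h_n=\#\K_{2n-2}(\Ocal)\quad(n\ge2).
\]

The torsion subgroup of $\H^1(\Ocal[1/p],\Z_p(n))$ is $\H^0(F,\Q_p/\Z_p(n))$. By the choice of $t$, it maps isomorphically onto $\H^1(\kappa(t),\Z_p(n))$. Hence
\begin{equation}\label{eq:w}
\ord_pw_n=\ord_p(|t|^n-1).
\end{equation}
It also follows that, for $n\ge1$, the module
\[
M_n=\ker\bigl(\K_{2n-1}(\Ocal[1/v])\otimes\Z_p\to\H^1(\kappa(t),\Z_p(n))\bigr)
\]
is a complement to the torsion subgroup. It is free of rank $\rho_n$ and is a direct summand of $\H^1(\Ocal[1/p],\Z_p(n))$. We fix morphisms
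\[
\gamma^0_{n,j}\colon\RG(\Ocal[1/p],\Z_p(n))\longrightarrow\Z_p[-1],\qquad1\le j\le\rho_n,
\]
in the derived category of $\Z_p$ which restrict to a basis of the dual of $M_n$.

\subsection{Chern classes}
Let $Q$ be a finite set of primes not dividing $pt$, and let a group $\Gamma$ act on a finitely generated projective $\Ocal[1/vQ]$-module. Let $R$ be $\Z/p^k$ or $\Z_p$. Grothendieck's equivariant Chern class \cite{Gr} is a morphism
\[
c_n\colon C_*(\Gamma,R)\longrightarrow\RG(\Ocal[1/pQ],R(n))[2n].
\]
Composing it with a morphism $\gamma\colon\RG(\Ocal[1/pQ],R(n))\to R[-1]$ gives a class $c_n(\gamma)\in\H^{2n-1}(\Gamma,R)$. This construction commutes with reduction of coefficients.

The ring $R=\Z/p^k$ is self-injective. For this ring, $\gamma$ is therefore the same as a linear form on $\H^1(\Ocal[1/pQ],R(n))$, and linear forms on submodules extend. For the same reason, $c_n(\gamma)$ is determined by the composite
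\begin{equation}\label{eq:cn}
\H_{2n-1}(\Gamma,R)\xrightarrow{\ c_n\ }\H^1(\Ocal[1/pQ],R(n))\xrightarrow{\ \gamma\ }R .
\end{equation}

For an embedding $\sigma\colon F\to\Cbb$, the Chern class in Deligne cohomology lies in $\H^{2n-1}(\Gamma,(2\pi i)^{n-1}\Rbb)$. Dividing it by $(2\pi i)^{n-1}$ gives a real class $\beta_{n,\sigma}$. For example, $\beta_{1,\sigma}=\pm\log|\sigma\det|$. We let $\sigma$ run over the complex places if $n$ is even, and over all infinite places if $n$ is odd. With the same normalization, $\Reg_n$ is the covolume of $\K_{2n-1}(\Ocal[1/v])$ in $\Rbb^{\rho_n}$ under Beilinson's regulator. We use this definition also for $n=1$.

We need two standard facts.
\begin{enumerate}
\item[(C1)] For $Q=\emptyset$, the classes $c_n(\gamma)$ with coefficients in $\Q_p$ and the classes $\beta_{n,\sigma}$ come from primitive classes on $\mathrm{BGL}(\Ocal[1/v])^+$. This follows from the Whitney formula, because $\H^0$ vanishes in positive weights. On $\K_{2n-1}$, the class $c_n$ induces $\pm(n-1)!$ times the map \eqref{eq:QL} (the Kummer map if $n=1$), and $\beta_{n,\sigma}$ induces $\pm(n-1)!$ times Beilinson's regulator \cite{DF,BG}.
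\item[(C2)] The class $\beta_{n,\sigma}$ is represented by an invariant form on $\GL_N(\Cbb)/\mathrm U(N)$. The corresponding class on the compact dual $\mathrm U(N)$ is $\doteq\pi\,\xi_{2n-1}$, where $\xi_{2n-1}\in\H^{2n-1}(\mathrm U(N),\Z)$ is the suspension of the $n$-th Chern class. This is the theorem that Borel's class is twice Beilinson's \cite[Theorem 10.9]{BG}.
\end{enumerate}

\begin{lemma}\label{lem:compare}
There is a unit $u\in\Z_p^\times$ with the following property. Let $\Gamma$ act on a finitely generated projective $\Ocal[1/v]$-module, and let $z\in\H_*(\Gamma,\Q)$. Then
\[
\frac{\bigl\langle\prod_{n\le N}\prod_\sigma\beta_{n,\sigma},\,z\bigr\rangle}{\Reg_1\cdots\Reg_N}
\quad\text{is rational and equals}\quad
u\cdot\Bigl\langle\prod_{n\le N}\prod_jc_n(\gamma^0_{n,j}),\,z\Bigr\rangle .
\]
\end{lemma}
\begin{proof}
By the Milnor--Moore theorem, $\H_*(\mathrm{BGL}(\Ocal[1/v])^+,\Q)$ is the exterior algebra on the rational odd $\K$-groups. By (C1), both pairings depend only on the component of $z$ in the line $\bigotimes_{n\le N}\bigwedge^{\rho_n}\K_{2n-1}(\Ocal[1/v])_\Q$. Write this component as $\alpha\in\Q$ times an integral generator, and put $f=\prod_n(n-1)!^{\rho_n}$. The archimedean pairing is $\pm\alpha f\prod_n\Reg_n$. The $p$-adic pairing is $\alpha f$ times a fixed unit, since \eqref{eq:QL} is an isomorphism.
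\end{proof}

\section{Selmer groups and auxiliary primes}

This section contains the Galois cohomology needed for Step II. From now on $R=\Z/p^k$ with $k\ge2$.

\subsection{Choice of primes}
A \textbf{Kolyvagin prime} is a prime $q\nmid pt$ of $F$ which splits completely in $F(\mu_{p^k})$. Fix a primitive $p^k$-th root of unity and, for each such $q$, an embedding $F(\mu_{p^k})\subset F_q$. Kummer theory then identifies $\H^1(F_q,R(n))$ with $F_q^\times\otimes R\cong R^2$ for all $n$. Let $o_q$ be the valuation, and complete it to a basis $o_q,x_q$ of the dual module. The kernel of $o_q$ is the unramified line.

Let $Q$ be a set of $s$ Kolyvagin primes, and let $1\le n\le N$. We define Selmer groups $\Sel_n\subset\H^1(F,\F_p(n))$ by the following local conditions.
\begin{itemize}
\item At $w\mid p$ there is no condition, except that for $n=1$ and $w\ne v$ we take the image of the local units.
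\item At $t$ we take the zero subspace.
\item At $q\in Q$ we take a subspace $\mathcal L_q$, to be specified.
\item At all other primes we take the unramified classes.
\end{itemize}
The orthogonal conditions define $\Sel_n^*\subset\H^1(F,\F_p(1-n))$. We claim that
\begin{equation}\label{eq:GW}
\dim\Sel_n-\dim\Sel_n^*=\rho_n+\sum_{q\in Q}(\dim\mathcal L_q-1).
\end{equation}
Indeed, write $h^0$ for $\dim\H^0$ and $\mathcal L_w$ for the local condition at $w$. By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, the left side equals
\[
h^0(F,\F_p(n))-h^0(F,\F_p(1-n))+\sum_w\bigl(\dim\mathcal L_w-h^0(F_w,\F_p(n))\bigr).
\]
The term at $t$ cancels the first global term. A prime $w\mid p$ contributes $[F_w:\Q_p]$, plus $h^0(F_w,\F_p(1-n))$ if there is no condition at $w$. Under (a) or (b), these extra terms add up to $h^0(F,\F_p(1-n))$. The infinite places contribute $\rho_n-[F:\Q]$. This proves \eqref{eq:GW}.

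Let $\overline S_n$ be the Selmer group with no condition at the primes of $Q$. A \textbf{choice} is a family $\lambda=(\lambda_q)_{q\in Q}$ with $\lambda_q\in\{o_q,x_q\}$. It defines groups $\Sel_n(\lambda)$ and $\Sel_n^*(\lambda)$ by $\mathcal L_q=\ker\lambda_q$. If we replace $\mathcal L_q$ by $0$ at a single prime $q$, we write $\Sel_n(\lambda)_q$ and $\Sel_n^*(\lambda)^q$.

\begin{proposition}\label{prop:Q}
There is a finite set $Q$ of Kolyvagin primes with the following properties.
\begin{enumerate}
\item The class groups of $\Ocal_L[1/vQ]$ and $\Ocal[1/vQ]$ have order prime to $p$.
\item For all $n\le N$ we have $\dim\overline S_n=\rho_n+s$. There is a choice $\lambda^0$ such that the forms $\lambda_q^0$ are linearly independent on $\overline S_n$ for all $n\le N$.
\item For each $n\le N$ and $q\in Q$, there is a choice $\lambda$ such that $o_q$, $x_q$ and the $\lambda_{q'}$ for $q'\ne q$ are linearly independent on $\overline S_n$.
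\end{enumerate}
\end{proposition}
\begin{proof}
We begin with two observations.

\emph{(i) Suppose that for each $n\le N$ we are given a non-zero class in a group $\Sel_n$ and at most one non-zero class in a group $\Sel_n^*$, depending only on $n$ modulo $d$. Then there are infinitely many Kolyvagin primes at which all these classes are non-zero.}

Put $K=F(\mu_{p^k})$. Each class vanishes at $t$ or at $v$, and both primes have full decomposition group in $K/F$. So each class restricts to a non-zero homomorphism from $\Gal(\overline K/K)$ to $\F_p$. These homomorphisms are eigenvectors for $\Gal(K/F)$, and each eigencharacter occurs at most twice. Different eigenspaces are independent, and a vector space is not a union of two hyperplanes. Hence some element of $\Gal(\overline K/K)$ is killed by none of them. Now apply Chebotarev's theorem.

The Selmer structures for $n\le N$ themselves depend only on $n$ modulo $d$, so (i) lets us treat all $n$ at once.

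\emph{(ii) Suppose that localization at a new Kolyvagin prime $q'$ is non-zero on $\Sel_n$. Then imposing $\mathcal L_{q'}=0$ does not change $\Sel_n^*$, and imposing $\mathcal L_{q'}=\ker x_{q'}$ replaces $\Sel_n^*$ by the kernel of localization at $q'$.}

The first assertion follows from \eqref{eq:GW}, since $\dim\Sel_n$ drops by one. The second follows from the first, since the orthogonal complement of $\ker x_{q'}$ meets the unramified line trivially. Note also that imposing $\ker o_{q'}$ changes nothing.

The maximal unramified abelian extension of $L$ in which $v$ splits is linearly disjoint from $K$ over $L$. So we can start with a set $Q$ satisfying (1) for $L$. It then satisfies (1) for $F$, because $p\nmid d$, and so does any larger set. Take any choice on $Q$. By \eqref{eq:GW}, the groups $\Sel_n(\lambda)$ are never zero; this is where we use the complex place. By (i) and (ii), we can add a prime so as to lower the dimension of every non-zero $\Sel_n^*(\lambda)$, keeping the others zero. After finitely many steps we obtain $Q_0$ and $\lambda^0$ with $\Sel_n^*(\lambda^0)=0$ for all $n\le N$.

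For $q\in Q_0$, the group $\Sel_n^*(\lambda^0)^q$ has dimension at most one. If it is non-zero, then $\Sel_n(\lambda^0)_q=\Sel_n(\lambda^0)$ by \eqref{eq:GW}. Use (i) to pick distinct new primes $\hat q$, one for each $q\in Q_0$, such that localization at $\hat q$ is non-zero on every $\Sel_n(\lambda^0)$ and on every non-zero $\Sel_n^*(\lambda^0)^q$. Let $Q$ consist of $Q_0$ and the $\hat q$. Extend $\lambda^0$ by $o_{\hat q}$.

We claim that for each $n$ and each prime of $Q$, the dual Selmer group relaxed at that prime vanishes for some choice. At $\hat q$, the choice $\lambda^0$ works by (ii). At $q\in Q_0$, either $\lambda^0$ works, or by (ii) it works after changing $o_{\hat q}$ to $x_{\hat q}$.

Finally, \eqref{eq:GW} gives $\dim\overline S_n=\rho_n+s$ and $\dim\Sel_n(\lambda^0)=\rho_n$. For the choices just found it gives $\dim\Sel_n(\lambda)_q=\rho_n-1$. This proves (2) and (3).
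\end{proof}

\subsection{Vectors of minors}
Fix $Q$ as in Proposition~\ref{prop:Q}. Define submodules $S_n\subset\H^1(\Ocal[1/pQ],R(n))$ by
\[
S_1=U\otimes R,\qquad S_n=\ker\bigl(\H^1(\Ocal[1/pQ],R(n))\to\H^1(\kappa(t),R(n))\bigr)\quad(n\ge2),
\]
where $U=\ker(\Ocal[1/vQ]^\times\to\kappa(t)^\times)$.

\begin{lemma}\label{lem:free}
For $n\le N$, the module $S_n$ is free of rank $\rho_n+s$, we have $S_n/p=\overline S_n$, and $M_n\otimes R$ is a direct summand of $S_n$. Contracting a generator of $\bigwedge^{\rho_n+s}S_n$ with $\bigwedge_qo_q$ gives $h_n$ times a generator of $\bigwedge^{\rho_n}(M_n\otimes R)$.
\end{lemma}
\begin{proof}
For $n=1$, this follows from Kummer theory, Proposition~\ref{prop:Q}(1) and the exact sequence
\[
0\to M_1\to U\otimes\Z_p\to\Z_p^Q\to\Cl(\Ocal[1/v])\otimes\Z_p\to0.
\]

Let $n\ge2$. Let $C_Q$ be the fibre of $\RG(\Ocal[1/pQ],\Z_p(n))\to\RG(\kappa(t),\Z_p(n))$, and put $C=C_\emptyset$. Tensor products of complexes are derived. By the choice of $t$, the complex $C_Q\otimes R$ has cohomology only in degrees $1$ and $2$. We have $\H^1(C_Q\otimes R)=S_n$ and $\H^1(C_Q\otimes\F_p)=\overline S_n$. By \eqref{eq:QL},
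\begin{equation}\label{eq:C}
C\simeq\bigl[M_n\oplus\Z_p^a\xrightarrow{(0,B)}\Z_p^a\bigr],\qquad B\equiv0\bmod p,\quad\ord_p\det B=\ord_ph_n .
\end{equation}
Consider the localization triangle
\[
C\otimes R\to C_Q\otimes R\to\bigoplus_{q\in Q}\RG(\kappa(q),R(n-1))[-1].
\]
Modulo $p$ it gives an exact sequence $0\to\F_p^{\rho_n+a}\to\overline S_n\to\F_p^Q\to\H^2(C\otimes\F_p)=\F_p^a$. The last map is onto, because $\dim\overline S_n=\rho_n+s$. By Nakayama's lemma, $R^Q\to\H^2(C\otimes R)$ is onto. So the second map of the triangle is an isomorphism on $\H^2$, and
\[
C\otimes R\simeq\bigl[S_n\xrightarrow{(o_q)}R^Q\bigr].
\]
Thus $S_n$ has finite projective dimension over $R$, hence is free. The cohomology of $C_Q\otimes R$ is then free, so $S_n/p=\overline S_n$. Finally, the last complex is the direct sum of the reduction of the minimal complex \eqref{eq:C} and a contractible complex. This gives the remaining assertions.
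\end{proof}

Let $P=R[a_q,b_q:q\in Q]$ be a polynomial ring, and put $\ell_q=a_qo_q+b_qx_q$. Define
\[
\omega_n\in\textstyle\bigwedge^{\rho_n}S_n\otimes_RP
\]
by contracting a generator of $\bigwedge^{\rho_n+s}S_n$ with $\bigwedge_q\ell_q$. Its coordinates are the maximal minors of the matrix of the $\ell_q$. It is homogeneous of degree one in each pair $(a_q,b_q)$. We regard a choice $\lambda$ as a specialization of each pair to $(1,0)$ or $(0,1)$, and we write $o$ for the choice $(o_q)_q$.

\begin{proposition}[Rigidity]\label{prop:rigid}
Let $k'\le k$. Let $\Phi\in\bigl(\bigotimes_{n\le N}\bigwedge^{\rho_n}S_n\bigr)\otimes_RP$ be homogeneous of degree $N$ in each pair $(a_q,b_q)$. Suppose that for all $n$ and $q$, the contraction of $\Phi$ with $\ell_q$ in the $n$-th factor vanishes modulo $p^{k'}$. Then
\[
\Phi\equiv c\cdot\omega_1\otimes\dots\otimes\omega_N\pmod{p^{k'}}\qquad\text{for some }c\in\Z_p .
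\]
\end{proposition}
\begin{proof}
Work first modulo $p$. We claim that the coordinates of $\omega_n$ have no common factor. A common factor $g$ is homogeneous in each pair of variables. Fix $q$, and specialize the other pairs as in Proposition~\ref{prop:Q}(3). Then $\omega_n$ becomes $a_q\omega'+b_q\omega''$ with $\omega',\omega''$ linearly independent. So $g$ becomes a non-zero constant, and hence has degree zero in $(a_q,b_q)$. As $q$ was arbitrary, the claim follows. By Gauss's lemma, the coordinates of $\omega=\bigotimes_n\omega_n$ have no common factor either.

Over the fraction field of $P/p$, the $\ell_q$ are independent on $\overline S_n$. So the elements of $\bigwedge^{\rho_n}\overline S_n$ killed by all of them form the line spanned by $\omega_n$. Hence $\Phi=c\,\omega$ for a rational function $c$. By the claim, $c$ is a polynomial. It is constant, since $\Phi$ and $\omega$ have the same degrees.

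Now lift $c$ to $\Z_p$, subtract $c\,\omega$ from $\Phi$, divide by $p$, and use induction on $k'$.
\end{proof}

\section{Fundamental classes and zeta values}

\subsection{The spaces}
Let $V$ be an $F$-vector space of dimension $N$, and let $G=\GL(V)$, viewed as a discrete group. Put $G_w=\GL(V\otimes_FF_w)$ and $G_\infty=\GL(V\otimes_\Q\Rbb)$, and let $G_\Abb$ be the adelic group. Let $K_\infty\subset G_\infty$ be maximal compact. Write $G_\infty/K_\infty=X\times\Rbb$, where $X=G_\infty/K_\infty\Rbb_{>0}$ and the last coordinate is $\log|\mathrm{Norm}\det|$.

Let $\varepsilon$ be the orientation character of $G$ on $X$. If $N$ is odd, it is trivial, and we put $\eu=1$. If $N$ is even, it is the product of the signs of the determinant at the real places. In that case we let $\eu\in\H^{r_1N}(G,\Z(\varepsilon))$ be the product of the Euler classes of $V$ at the real places. In both cases,
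\[
D:=\dim(X\times\Rbb)=\deg\eu+\sum_{n\le N}(2n-1)\rho_n .
\]

Let $\overline X$ be the Borel--Serre bordification of $X$, and let $\Bcal$ be the reduced Bruhat--Tits building of $G_v$. Let $\Delta$ be the Tits building of $V$. Let $\Delta_v$ be that of $V\otimes F_v$, with its compact $v$-adic topology. We use the following results of Borel and Serre \cite{BS1,BS2}.
\begin{itemize}
\item $\overline X$ is a contractible manifold with corners, on which $G$ acts smoothly. Arithmetic subgroups act properly and cocompactly. The boundary is equivariantly homology equivalent to $\Delta$.
\item $\Bcal$ has a contractible equivariant compactification $\Bcal\cup\Delta_v$.
\item The reduced homology of $\Delta$ and the reduced cohomology of $\Delta_v$ are free abelian and concentrated in degree $N-2$.
\end{itemize}
Write $C_*(\pt,\Delta)$ for the cone of $C_*(\Delta)\to\Z$, and $\RG(\pt,\Delta_v)$ for the fibre of $\Z\to\RG(\Delta_v)$. These results and Poincar\'e duality give equivariant isomorphisms
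\begin{equation}\label{eq:BS}
\RG_c(\overline X,\Z(\varepsilon))\simeq C_*(\pt,\Delta)[1-D],\qquad\RG_c(\Bcal,\Z)\simeq\RG(\pt,\Delta_v).
\end{equation}
Put $\Pcal=\overline X\times\Rbb\times\Bcal$. Its compactly supported cohomology is concentrated in degree $D$. The natural map $\Delta\to\Delta_v$ pairs the two right sides of \eqref{eq:BS}. It thus defines a $G$-invariant linear form
\[
\mu_0\colon\H_c^D(\Pcal,\Z(\varepsilon))\longrightarrow\Z .
\]

For $q\in Q$, let $\Spl_q$ be the space of unordered splittings of $V\otimes F_q$ into $N$ lines. It is the quotient of $G_q$ by the monomial group $W_q=F_q^\times\wr\mathfrak S_N$. Give it the invariant measure for which the splittings compatible with a given lattice have volume one. The number of splittings of $\kappa(q)^N$ is a power of $|q|$ times
\[
\prod_{j\le N}\frac{|q|^j-1}{j\,(|q|-1)},
\]
which is a $p$-adic unit because $|q|\equiv1\bmod p$. Since principal congruence subgroups and their conjugates have pro-order prime to $p$, it follows that every orbit of such a subgroup has volume in $\Z_{(p)}^\times$. In particular, the measure takes values in $\Z_{(p)}$.

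Let $Y_q=G_q\times_{W_q}\Rbb^N$ be the space of splittings together with a norm on each line. It is an affine bundle over $\Spl_q$. Its orientation sheaf $\sgn_q$ comes from the sign character of $\mathfrak S_N$. The cohomology $\H_c^*(Y_q,R(\sgn_q))$ is concentrated in degree $N$, where it is the module of locally constant functions of compact support on $\Spl_q$.

\begin{construction}\label{con:Z}
Let $\Omega_Q$ be the set of pairs consisting of an $\Ocal[1/vQ]$-lattice $E\subset V$ and a basis of $E/tE$. Put
\[
Y_Q=\Pcal\times\prod_{q\in Q}Y_q\times\Omega_Q,\qquad Z_Q=G\backslash Y_Q .
\]
By the product formula, the factor $\Rbb$ may be traded for the central direction of the extended building at $v$. So $Y_Q$ is the product of $\overline X$ with a space on which the finite adelic group acts properly and cocompactly. Hence $G$ acts properly and cocompactly on $Y_Q$. It acts freely because of the level structure at $t$.

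We always twist coefficients by $\varepsilon\prod_q\sgn_q$ when integrating, and omit this from the notation. The cohomology $\H_c^*(Y_Q,R)$ is concentrated in degree $D+Ns$. The form $\mu_0$, the measures on the $\Spl_q$, and summation over $\Omega_Q$ define a $G$-invariant linear form $\mu$ on it. The trace map identifies its $G$-coinvariants with the top cohomology group of $Z_Q$. So $\mu$ descends to a map
\[
\int_{Z_Q}\colon\H^{D+Ns}(Z_Q,R)\longrightarrow R .
\]
With $\emptyset$ in place of $Q$, the construction is integral, and gives a class $[Z_\emptyset]\in\H_D(Z_\emptyset,\Z(\varepsilon))$.
\end{construction}

The space $Z_Q$ is a finite disjoint union of quotients by stabilizers $\Gamma$ of points of $\Omega_Q$. Each $\Gamma$ acts on a lattice $E$, so we obtain classes $c_n(\gamma)$, $\beta_{n,\sigma}$ and $\eu$ on $Z_Q$.

\subsection{The volume formula}
Define
\[
J=\Bigl\langle\eu\cdot\prod_{n\le N}\prod_jc_n(\gamma_{n,j}^0),\,[Z_\emptyset]\Bigr\rangle\in\Z_p .
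\]
This number depends neither on $k$ nor on $Q$.

\begin{proposition}\label{prop:volume}
We have $\ord_pJ=\ord_p(h_1\cdots h_N)+\delta_2+\dots+\delta_N$. In particular, $J\ne0$.
\end{proposition}
\begin{proof}
Let $\varphi$ be the invariant $D$-form on $X\times\Rbb$ which represents $\eu\cdot\prod\beta_{n,\sigma}$. We compute $\langle\varphi,[Z_\emptyset]\rangle$ and then apply Lemma~\ref{lem:compare}.

\emph{Step 1: The boundary.} The corner of $\overline X$ attached to a parabolic subgroup has coordinates $t_j\in[0,\infty)$ given by the simple roots. In these coordinates an invariant volume form is $\prod_jt_j^{m_j-1}dt_j$ times a smooth form on the face. The $m_j$ are the coefficients of the sum of the roots in the unipotent radical, so they are positive integers. Thus $\varphi$ extends smoothly to $\overline X\times\Rbb$. It vanishes on the boundary for reasons of degree. The pairing therefore depends only on the image of $[Z_\emptyset]$ in the homology relative to the part of $Z_\emptyset$ over $\partial\overline X$.

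This image is given by the restriction of $\mu_0$ to $\RG_c(X\times\Rbb\times\Bcal)$. Under \eqref{eq:BS}, the map $\RG_c(X)\to\RG_c(\overline X)$ corresponds to $\Z\to C_*(\pt,\Delta)$. So the image is the product of the fundamental class of $X\times\Rbb\times\Omega_\emptyset$ with the equivariant Borel--Moore class
\[
f\colon\RG_c(\Bcal)\longrightarrow\RG(\Bcal)\simeq\Z .
\]

\emph{Step 2: The class $f$.} Let $C_*$ and $C_c^*$ be the finite chains and cochains of the barycentric subdivision of $\Bcal$. The vertices of each simplex $\tau$ are invariantly ordered. Let $\epsilon\colon C_*\to\Z$ be the augmentation. In the equivariant derived category, $f$ is represented by the diagram
\[
C_c^*\xleftarrow[\sim]{\ 1\otimes\epsilon\ }C_c^*\otimes C_*\xrightarrow{\ \mathrm{ev}\ }\Z .
\]
View $C_c^*\otimes C_*$ as the complex of endomorphisms of $C_*$ with finitely many non-zero matrix entries. Then $\mathrm{ev}$ is the alternating trace. Sending $\psi\in C_c^*$ to the cap product with $\psi$ is an equivariant chain map, and it is a section of $1\otimes\epsilon$. For $\psi$ of degree zero, the alternating trace of this operator is $\sum_\tau(-1)^{\dim\tau}\psi(\tau_0)$, where $\tau_0$ is the first vertex of $\tau$. Hence $f$ is the class of the invariant $0$-cycle $\sum_\tau(-1)^{\dim\tau}[\tau_0]$.

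It follows that
\[
\langle\varphi,[Z_\emptyset]\rangle=\pm\sum_{\tau\bmod G_v}(-1)^{\dim\tau}\int_{G\backslash(X\times\Rbb\times G_v/G_{v,\tau}\times\Omega_\emptyset)}\varphi ,
\]
where $G_{v,\tau}$ is the stabilizer of $\tau$. Give each $\GL_N(\Ocal_w)$ volume one, and let $\varpi$ be a uniformizer at $v$, viewed in the centre of $G_v$. Serre's formula for the Euler--Poincar\'e measure \cite[\S3]{Se} reads
\[
\sum_{\tau\bmod G_v}\frac{(-1)^{\dim\tau}}{\vol(G_{v,\tau}/\varpi^\Z)}=\frac1N\prod_{n=2}^N(1-|v|^{n-1}).
\]
Here $N$ appears as the index of the type-preserving subgroup of $G_v$.

\emph{Step 3: Volumes.} Give $G_\infty$ and its compact form $G_u=\mathrm U(N)^{[F:\Q]}$ the measures defined by the form $\bigwedge_{\sigma\colon F\to\Cbb}\det(g^\sigma)^{-N}\bigwedge_{i,j}dg_{ij}^\sigma$. Then $\vol\mathrm U(N)\doteq\prod_{n\le N}\pi^n/(n-1)!$. The Tamagawa number of $\GL_N$ is one \cite{Weil}, which gives Siegel's formula
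\[
\vol(G\backslash G_\Abb/\varpi^\Z)=N\log|v|\cdot\prod_{n\le N}|\mathrm{disc}\,F|^{n-1/2}\zeta_F^*(n).
\]
Here $\zeta_F^*(1)$ is the residue, and $\zeta_F^*(n)=\zeta_F(n)$ for $n\ge2$.

The product of the $\xi_{2n-1}$ generates the top cohomology of $\mathrm U(N)$. With $\Z[1/2]$-coefficients, the top cohomology of $\mathrm U(N)/\mathrm{SO}(N)$ is generated by the product of the $\xi_{2n-1}$ for odd $n$, pulled back by $g\mapsto g\,{}^tg$, times the Euler class if $N$ is even \cite[Chapter III]{MT}. By (C2), the form on $G_u/K_\infty$ corresponding to $\varphi$ therefore has integral $\doteq\pi^{\sum\rho_n}$. By proportionality, the measure $|\varphi|$ is $\doteq\pi^{\sum\rho_n}/\vol(G_u)$ times the image of the measure on $G_\infty$. Altogether,
\[
\langle\varphi,[Z_\emptyset]\rangle\doteq\#\GL_N(\kappa(t))\cdot\log|v|\cdot\prod_{n=2}^N(1-|v|^{n-1})\cdot\prod_{n\le N}\left[|\mathrm{disc}\,F|^{n-\frac12}\zeta_F^*(n)\Bigl(\frac{(n-1)!}{\pi^n}\Bigr)^{[F:\Q]}\pi^{\rho_n}\right].
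\]
By the functional equation, the bracket is $\doteq\zeta_F^*(1-n)$. By the class number formula, $\log|v|\cdot\zeta_F^*(0)\doteq h_1\Reg_1/w_1$. The factors $1-|v|^{n-1}$ are $p$-adic units, because $v\mid p$. By \eqref{eq:w}, the number $\#\GL_N(\kappa(t))$ has the same valuation as $w_1\cdots w_N$. The proposition now follows from Lemma~\ref{lem:compare}, applied to $\eu\cap[Z_\emptyset]$.
\end{proof}

\section{Deformation of the fundamental class}

\begin{construction}
A homomorphism $\lambda\colon F_q^\times\otimes R\to R$ is a cohomology class of degree one. Its $j$-th external power \cite[Chapter VII]{SE} is a class
\[
\theta_j(\lambda)\in\H^j\bigl((F_q^\times\otimes R)\wr\mathfrak S_j,\,R(\sgn)\bigr)
\]
which restricts to $\lambda\times\dots\times\lambda$ on the base group. Put
\[
\theta_q=\sum_{j=0}^Na_q^jb_q^{N-j}\,\mathrm{cor}_{\mathfrak S_j\times\mathfrak S_{N-j}}^{\mathfrak S_N}\bigl(\theta_j(o_q)\times\theta_{N-j}(x_q)\bigr).
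\]
By the double coset formula, $\theta_q$ restricts to $\ell_q\times\dots\times\ell_q$ on the base group. At a choice $\lambda$, it specializes to $\theta_N(\lambda_q)$. The principal $W_q$-bundle $G_q\times\Rbb^N\to Y_q$ descends to $Z_Q$, so we may view $\theta_q$ as an element of $\H^N(Z_Q,R(\sgn_q))\otimes P$.

The groups $\Gamma$ act trivially on $E/tE$. So the first map in \eqref{eq:cn} lands in $S_n$, and the class $c_n(\gamma)$ on $Z_Q$ depends only on the restriction of $\gamma$ to $S_n$. These classes have odd degree. Hence
\begin{equation}\label{eq:Phi}
(\gamma_{n,j})_{n\le N,\ j\le\rho_n}\longmapsto\int_{Z_Q}\eu\cdot\prod_{n,j}c_n(\gamma_{n,j})\cdot\prod_{q\in Q}\theta_q
\end{equation}
is a multilinear form on the duals of the $S_n$, alternating for each $n$. It defines an element
\[
\Phi\in\Bigl(\bigotimes_{n\le N}\textstyle\bigwedge^{\rho_n}S_n\Bigr)\otimes_RP,
\]
homogeneous of degree $N$ in each pair $(a_q,b_q)$.
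\end{construction}

\begin{proposition}\label{prop:special}
Let $\gamma_{n,j}$ be any extension to $\H^1(\Ocal[1/pQ],R(n))$ of the reduction of $\gamma_{n,j}^0$. Then the value of $\Phi(o)$ on $(\gamma_{n,j})$ is $\pm J$ modulo $p^k$.
\end{proposition}
\begin{proof}
The group $W_q$ acts on $\Rbb^N$ through $\Z\wr\mathfrak S_N$. The class $\theta_N(o_q)$ is the image of the equivariant Thom class of $\Z^N\subset\Rbb^N$. Let $Z^0\subset Z_Q$ be the locus where all the norms are integral. By the projection formula, the integrand in \eqref{eq:Phi} is the Gysin image of the restriction of $\eu\prod c_n(\gamma_{n,j})$ to $Z^0$.

A splitting with integral norms is the same as a lattice at $q$ together with a compatible splitting. So $Z^0$ maps to $Z_\emptyset$, and the fibres are products of spaces of compatible splittings. Our class on $Z^0$ is the pullback of the class on $Z_\emptyset$ which defines $J$. On the covering spaces, pullback followed by the Gysin map sends the characteristic function of a lattice at $q$ to the characteristic function of the set of compatible splittings. That set has volume one.
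\end{proof}

The next proposition is the reason for the construction.

\begin{proposition}\label{prop:relation}
For all $n\le N$ and $q\in Q$, we have $N!\cdot c_n(\ell_q)\cdot\theta_q=0$ on $Z_Q$. Consequently $\Phi$ satisfies the hypothesis of Proposition~\ref{prop:rigid} with $k'=k-\ord_pN!$.
\end{proposition}
\begin{proof}
Let $Z'\to Z_Q$ be the covering of degree $N!$ which orders the lines at $q$. By transfer, it suffices to prove that $c_n(\ell_q)\,\theta_q=0$ on $Z'$. The $N$ lines define $F_q^\times$-torsors on $Z'$. Pushing them out along $\ell_q$ gives classes $u_1,\dots,u_N\in\H^1(Z',R)\otimes P$, and $\theta_q=\pm u_1\cdots u_N$ on $Z'$.

Let $\mathcal G=\Gal(\overline F_q/F_q)$, and let $\mathcal C$ be the sheaf of continuous $F_q$-valued functions on $Z'$. Consider the topos $Z'\times\mathrm B\mathcal G$ of sheaves on $Z'$ with a continuous action of $\mathcal G$. Equip it with the ring $\mathcal C\otimes_{F_q}\overline F_q$. The stalks of this ring are strictly henselian local rings. So its vector bundles have Chern classes in $\H^{2n}(Z'\times\mathrm B\mathcal G,R(n))$, which are functorial and satisfy the Whitney formula \cite{Gr}. The local system $E$ gives such a bundle. By functoriality, its Chern classes are the pullbacks of the classes $c_n$ of Section~2. This bundle is a sum of $N$ line bundles, so $c_n$ is the $n$-th elementary symmetric function $e_n$ of their first Chern classes.

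A linear form $\lambda$ on $\H^1(F_q,R)=\mathrm{Hom}(\mathcal G,R)$ is evaluation at some element of $\mathcal G$. Restricting along the corresponding map $\Z\to\mathcal G$ gives a ring homomorphism to
\[
\H^*(Z'\times\mathrm B\Z,R)=\H^*(Z',R)\oplus\tau\,\H^*(Z',R),\qquad\deg\tau=1,\quad\tau^2=0 .
\]
The coefficient of $\tau$ in $c_n$ is $\pm c_n(\lambda)$. By Kummer theory, the first Chern class of the $i$-th line maps to $y_i\pm\tau u_i(\lambda)$. Here $y_i$ does not depend on $\lambda$, and $u_i(\lambda)$ is the pushout of the $i$-th torsor along $\lambda$. Taking $\lambda=o_q$ and $\lambda=x_q$ and using linearity, we obtain
\[
c_n(\ell_q)=\pm\sum_iu_i\,\frac{\partial e_n}{\partial y_i}(y_1,\dots,y_N).
\]
Since $p$ is odd, $u_i^2=0$. So the product with $u_1\cdots u_N$ vanishes.
\end{proof}

\section{Equivariant localization}

In this section $N=md+\nu$ with $m\ge1$ and $\nu\in\{0,1\}$, where $\nu=0$ if $d=1$. In case (b) this forces $m=1$ and $\nu=0$. All cohomology has coefficients in $\F_p$, and we drop $Q$ from the notation $Y_Q,Z_Q,\Omega_Q$. Our goal is the following.

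\begin{theorem}\label{thm:primitive}
Let $\lambda^0$ be as in Proposition~\ref{prop:Q}. Then $\Phi(\lambda^0)\not\equiv0\pmod p$.
\end{theorem}

\subsection{The fixed locus}
Take $V=L^m\oplus F^\nu$, and put
\[
A=\mu_p^m\subset T=(L^\times)^m\times(F^\times)^\nu\subset G,\qquad\mathfrak O=\Ocal_L[1/vQ]^m\times\Ocal[1/vQ]^\nu .
\]
Let $\chi_1,\dots,\chi_N\colon T\to L^\times$ be the eigenvalues of $T$ on $V\otimes_FL$. We call their restrictions to $A$ the \textbf{weights}. They are distinct, so $T$ is the centralizer of $A$. They lie on the coordinate axes of the character group $\widehat A\cong\F_p^m$. Let $T_q\subset G_q$ be the split torus with eigenvalues $\chi_i$.

A basis of $\mathfrak O/t$ gives a homomorphism $\iota\colon A\to\GL_N(\kappa(t))$. The group $\GL_N(\kappa(t))$ acts on $Y$ on the right, by changing the basis of $E/tE$. We let $A$ act on $Y$ and $Z$ by
\[
a*y=a\,y\,\iota(a)^{-1}.
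\]
This action preserves $\mu$. Let $\Acal_q\subset Y_q$ be the fibre over the splitting into weight lines.

\begin{lemma}\label{lem:fixed}
\begin{enumerate}
\item We have $Z^A=T\backslash Y^A$, and $Y^A=\Pcal^A\times\prod_qY_q^A\times\Omega^A$.
\item The number of $T$-orbits on $\Omega^A$ is prime to $p$. Every point has the same stabilizer $\Lambda$. It is free abelian of rank $\sum_{n\le N}(\rho_n+s)$, and the $\chi_i$ embed $\Lambda/p$ in $(L^\times/p)^N$.
\item The space $\Pcal^A$ is acyclic. Its compactly supported cohomology is one-dimensional, and lies in degree $\rk\Lambda-Ns$.
\item We have $Y_q^A=\Acal_q$, unless $d=p-1$ and $\nu=1$. In that case $Y_q^A$ is the disjoint union of $\Acal_q$ and $m$ \textbf{exceptional} pieces of the form $T_q\times_{T'}\Rbb^{N-p+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $y\in Y$ maps to $Z^A$. As $G$ acts freely, there is a unique homomorphism $\phi\colon A\to G$ with $y\,\iota(a)=\phi(a)y$. Its reduction modulo $t$ is $\iota$. Since $t\nmid p$, this determines the character of $\phi$, so $\phi$ is conjugate in $G$ to the inclusion. Thus $y\in G\cdot Y^A$. By freeness again, an element of $G$ which takes one point of $Y^A$ to another centralizes $A$.

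(2) The image of $\Ocal[1/vQ][A]$ in $\mathrm{End}(V)$ is $\mathfrak O$. In case (a), this holds because $p$ is invertible. In case (b), it holds because $\Ocal[\mu_p]=\Ocal_L$. So $\Omega^A$ is the set of fractional $\mathfrak O$-ideals together with a generator modulo $t$. The set of $T$-orbits is the ray class group of $\mathfrak O$ modulo $t$, and $\Lambda=\ker(\mathfrak O^\times\to(\mathfrak O/t)^\times)$.

By the choice of $t$, the $p$-power roots of unity in $\mathfrak O$ map isomorphically onto the $p$-part of $(\mathfrak O/t)^\times$. With Proposition~\ref{prop:Q}(1), this shows that the ray class group has order prime to $p$. It also shows that $\Lambda\otimes\Z_p$ is a direct summand of $\mathfrak O^\times\otimes\Z_p$, which gives the embedding. The prime $v$ has one extension to $L$, and each $q$ has $d$. So Dirichlet's theorem gives
\[
\rk\Lambda=m\bigl(\tfrac12[L:\Q]+ds\bigr)+\nu(r_1+r_2+s)=\sum_{n\le N}(\rho_n+s).
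\]
For the last equality, note that $d$ is even if $r_1>0$.

(3) The space $\Pcal$ is a finite-dimensional contractible polyhedron, so $\Pcal^A$ is acyclic by Smith theory. By (1), the group $\Lambda$ acts freely, properly and cocompactly on the acyclic space $\Pcal^A\times\prod_q\Acal_q$. The compactly supported cohomology of this space is therefore $\H^*(\Lambda,\F_p[\Lambda])$. This is one-dimensional and lies in degree $\rk\Lambda$.

(4) Suppose that $A$ permutes the lines of a splitting non-trivially. A non-trivial orbit spans an induced representation, whose weights form a coset of a non-zero subgroup of $\widehat A$. Since $p\ge3$, such a coset in the union of the axes must be an axis. This requires $d=p-1$ and $\nu=1$. The trivial weight occurs once, so there is only one non-trivial orbit, and the other lines are weight lines.

For a given axis, call the sum of its $p$ weight lines the block. The orbit consists of the $A$-translates of a line spanned by a vector of the block with no zero coordinate. So $T_q$ acts transitively on these splittings. The stabilizer is
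\begin{equation}\label{eq:Tprime}
T'=(F_q^\times\times C)\times(F_q^\times)^{N-p}.
\end{equation}
Here the first $F_q^\times$ consists of the scalars on the block, and $C\cong\Z/p$ is the image of $A$ there. The $A$-fixed norms form a copy of $\Rbb^{N-p+1}$.
\end{proof}

For $x\in\Omega^A$, put $Y_x=\Pcal^A\times\prod_q\Acal_q\times\{x\}$ and $Z_x=\Lambda\backslash Y_x$. We call the $Z_x$ the \textbf{principal} components of $Z^A$. We have $\H^*(Z_x)=\H^*(\Lambda)$. Fix a generator $\eta$ of $\H^{\rk\Lambda}(\Lambda)$, and let $\eta_x$ be the corresponding class on $Z_x$. It is the trace of a generator $\tilde\eta_x$ of $\H_c^*(Y_x)$.

\subsection{The localized integral}
Let $\mathcal H$ be the ring obtained from $\H^*(A)$ by inverting the Bocksteins of all non-zero characters. We use the localization theorem \cite[\S4]{Qu} in the following form. If $A$ acts on a locally compact Hausdorff space $\mathcal Y$, then restriction induces an isomorphism
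\[
\H^*(A,\RG_c(\mathcal Y))\otimes_{\H^*(A)}\mathcal H\xrightarrow{\ \sim\ }\H_c^*(\mathcal Y^A)\otimes_{\F_p}\mathcal H .
\]
The same holds with coefficients twisted by a sign character, as one sees on a double cover.

The integral on $Z$ is an invariant linear form on the top cohomology. It is therefore a morphism $\RG(Z)\to\F_p[-D-Ns]$ in the derived category of $\F_p[A]$-modules. The same applies to $\mu$. Passing to localized equivariant cohomology, we obtain $\mathcal H$-linear maps
\[
I\colon\H^*(Z^A)\otimes\mathcal H\to\mathcal H,\qquad\tilde I\colon\H_c^*(Y^A)\otimes\mathcal H\to\mathcal H .
\]
For an equivariant class $\alpha$ of degree $D+Ns$ on $Z$, we have
\begin{equation}\label{eq:loc}
\int_Z\alpha=I(\alpha|_{Z^A}).
\end{equation}
The map $\tilde I$ is the composite of $I$ with the trace for $Y^A\to Z^A$. Indeed, the trace commutes with restriction to $Z^A$. The set $Y^A$ is open and closed in the preimage of $Z^A$, and its complement there has no fixed points, so it contributes nothing after localization.

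\begin{lemma}\label{lem:unit}
The element $I(\eta_x)$ is a unit of $\mathcal H$, and it does not depend on $x$.
\end{lemma}
\begin{proof}
We have $I(\eta_x)=\tilde I(\tilde\eta_x)$. The finite ideles of $L^m\times F^\nu$ away from $v$ and $Q$ act on $Y$ through the factor $\Omega$. They commute with $A$, preserve $\mu$, and are transitive on $\Omega^A$. This gives the independence of $x$.

The prime $v$ does not split in $L$. So the $A$-stable subspaces of $V$ and of $V\otimes F_v$ are the same, namely the sums of the $m+\nu$ given summands. Thus $\Delta^A=\Delta_v^A$ is a sphere of dimension $m+\nu-2\ge-1$. Consider the maps
\[
C_*(\pt,\Delta)\otimes\RG(\pt,\Delta_v)\longleftarrow C_*(\pt,\Delta^A)\otimes\RG(\pt,\Delta_v)\longrightarrow C_*(\pt,\Delta^A)\otimes\RG(\pt,\Delta^A).
\]
They commute with the three evaluation pairings to $\F_p$. The last pairing is an equivalence. The right arrow is an isomorphism on localized equivariant cohomology, by the localization theorem for $\Delta_v$. So there is a localized equivariant class $\alpha_0$ on $\Pcal$, with compact support, such that $\mu_0(\alpha_0)=1$.

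For each $q$, let $U_q\subset\Spl_q$ be the orbit of the weight splitting under a small principal congruence subgroup of an $A$-stable lattice. It is $A$-stable, contains no other fixed point, and has volume prime to $p$. Let $\alpha$ be the product of $\alpha_0$ and the characteristic functions of the $U_q$ and of $\{x\}$. Then $\mu(\alpha)\in\F_p^\times$. The restriction of $\alpha$ to $Y^A$ is supported on $Y_x$, so it equals $h\tilde\eta_x$ for some $h\in\mathcal H$. Hence $h\,\tilde I(\tilde\eta_x)$ is a unit.
\end{proof}

\subsection{The integrand}
Choose the $\gamma_{n,j}$ so that, together with the $\lambda_q^0$, they form a basis of the dual of $\overline S_n$. The local system $E$ and the bundles defining $\theta_q$ are equivariant for $\GL_N(\kappa(t))$. So the reduction modulo $p$ of the integrand of \eqref{eq:Phi} at $\lambda^0$ extends to an $A$-equivariant class $\Psi$.

The quotient of $\H^*(A)$ by its nilradical is a polynomial ring. Let $\mathcal K$ be its fraction field, and extend scalars along $\mathcal H\to\mathcal K$. Let $y_i\in\mathcal K$ be the Bockstein of the $i$-th weight. The $y_i$ are distinct. So the Jacobian matrix
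\[
\mathcal J=\Bigl(\frac{\partial e_n}{\partial y_i}\Bigr)_{n,i\le N}
\]
of the elementary symmetric functions is invertible, its determinant being a Vandermonde determinant.

On $Z^A$, the equivariant Chern classes are pulled back from those of the representation of $\Lambda\times A$ on a lattice in $V$. The group $\H^1(\Ocal[1/pQ],\F_p(n))$ embeds in $\H^1(L,\F_p(n))=L^\times/p$, and over $L$ the representation is the sum of the $\chi_i$. Since $\Lambda$ is free abelian, Kummer theory gives $c_1(\chi_i)=y_i\pm\chi_i$. Here $\chi_i$ is viewed in $\H^1(\Lambda\times A)\otimes L^\times/p$, and its component in $\H^1(A)$ dies in $\mathcal K$. By the Whitney formula, $c_n(\gamma)$ therefore becomes the class $\pm\gamma\circ\psi_n\in\H^1(\Lambda)\otimes\mathcal K$, where
\[
\psi_n=\sum_i\mathcal J_{ni}\,\chi_i\colon\Lambda\otimes\mathcal K\longrightarrow\H^1(\Ocal[1/pQ],\F_p(n))\otimes\mathcal K .
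\]
The image of $\psi_n$ lies in $\overline S_n\otimes\mathcal K$. Indeed, the $\chi_i$ are congruent to $1$ modulo $t$ on $\Lambda$, and $\psi_1$ is the determinant. By Lemma~\ref{lem:fixed}(2) and the invertibility of $\mathcal J$, the map
\begin{equation}\label{eq:psi}
(\psi_n)_n\colon\Lambda\otimes\mathcal K\longrightarrow\bigoplus_{n\le N}\overline S_n\otimes\mathcal K
\end{equation}
is injective. The two sides have the same dimension, so it is an isomorphism.

If $\eu\ne1$, then $N$ and $d$ are even, so $\nu=0$. At a real place, $V$ is then a sum of complex lines with non-trivial $A$-action. Their Chern classes are torsion in $\H^2(\Lambda\times A,\Z)$, so they come from $A$. In all cases, $\eu$ thus becomes a non-zero element of $\mathcal K$.

\begin{lemma}\label{lem:principal}
There is $\alpha\in\mathcal K^\times$ such that $\Psi$ restricts to $\alpha\,\eta_x$ on every principal component $Z_x$.
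\end{lemma}
\begin{proof}
On $Z_x$ we have
\[
\theta_q(\lambda^0)=\pm\prod_i\lambda_q^0\circ\chi_i=\pm\det(\mathcal J)^{-1}\prod_n\lambda_q^0\circ\psi_n .
\]
So, up to a non-zero scalar, $\Psi$ is the product of all the classes $\gamma_{n,j}\circ\psi_n$ and $\lambda_q^0\circ\psi_n$. By \eqref{eq:psi}, these form a basis of $\H^1(\Lambda)\otimes\mathcal K$. Nothing in this formula depends on $x$.
\end{proof}

\begin{lemma}\label{lem:exceptional}
The map $I$ vanishes on the restriction of $\Psi$ to the complement of the principal components in $Z^A$.
\end{lemma}
\begin{proof}
The complement is a disjoint union of spaces $Z'=\Lambda\backslash Y'$. Here $Y'$ is obtained from some $Y_x$ by replacing $\Acal_q$ with an exceptional piece at $j\ge1$ primes. By Lemma~\ref{lem:fixed}, the cohomology $\H_c^*(Y')$ is concentrated in degree $D'=\rk\Lambda-j(p-1)$.

Let $q$ be one of these $j$ primes. As $k\ge2$, the class $\lambda=\lambda_q^0$ has zero Bockstein. By Steenrod's formula \cite[Chapter VII]{SE}, the class $\theta_p(\lambda)$ restricts on $F_q^\times\times C$ to a multiple of $\lambda\times w^{(p-1)/2}$, where $w$ generates $\H^2(C)$. So on the group $T'$ of \eqref{eq:Tprime}, the class $\theta_N(\lambda)$ is a product of $N-p+1$ classes of degree one and a power of $w$.

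The classes of degree one extend to $T_q$, because the scalar on the block is the coordinate of trivial weight. The class $w$ extends to $T_q$ as the Chern class of a character of finite order. The pullback of this Chern class to $\Lambda\times A$ comes from $A$. Hence $\theta_q(\lambda^0)|_{Z'}$ is pulled back from $\H^{N-p+1}(\Lambda)\otimes\mathcal K$. Counting degrees, we see that $\Psi|_{Z'}$ is pulled back from $\H^{D'}(\Lambda)\otimes\mathcal K$.

Let $K$ be the maximal compact subgroup of $T_q$, for one exceptional $q$. It acts on $Y'$ through the factor at $q$, and the map $Z'\to\mathrm B\Lambda$ factors through $Z'/K$. The cohomology $\H_c^*(Y'/K)$ is again concentrated in degree $D'$. So $\Psi|_{Z'}$ is the trace of a $K$-invariant element of $\H_c^{D'}(Y')\otimes\mathcal K$. In the variable $T_q/T'$, such an element is a combination of characteristic functions of $K$-orbits.

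Each $K$-orbit is a disjoint union of $(|q|-1)^{p-1}/p$ translates of an orbit of the principal congruence subgroup of $K$. This number is divisible by $p$. The map $\tilde I$ is invariant under $K$, because $K$ commutes with $A$ and preserves $\mu$. So $\tilde I$ kills our element.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
By \eqref{eq:loc} and Lemmas~\ref{lem:principal} and~\ref{lem:exceptional}, the image in $\mathcal K$ of $\int_Z\Psi\in\F_p$ is
\[
\#(T\backslash\Omega^A)\cdot\alpha\cdot I(\eta_x).
\]
This is non-zero by Lemmas~\ref{lem:fixed}(2) and~\ref{lem:unit}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:volume}, the $p$-adic integer $J$ is non-zero. Choose $k\ge2$ such that $k'=k-\ord_pN!$ exceeds $\ord_pJ$. Then choose $Q$ by Proposition~\ref{prop:Q}. By Propositions~\ref{prop:relation} and~\ref{prop:rigid}, there is $c\in\Z_p$ with
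\[
\Phi\equiv c\cdot\omega_1\otimes\dots\otimes\omega_N\pmod{p^{k'}}.
\]
Specialize at the choice $o$, and evaluate on extensions of the $\gamma_{n,j}^0$. Proposition~\ref{prop:special} and Lemma~\ref{lem:free} give
\[
J\equiv u\,c\,h_1\cdots h_N\pmod{p^{k'}},\qquad u\in\Z_p^\times .
\]
Since $\ord_pJ<k'$, the two sides have the same valuation. By Proposition~\ref{prop:volume},
\[
\delta_2+\dots+\delta_N=\ord_pc\ge0 .
\]
If $N\equiv0$ or $1\pmod d$, then $\Phi\not\equiv0\pmod p$ by Theorem~\ref{thm:primitive}. So $c$ is a unit, and equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose first that $F$ has a complex place. As $d\le2$, every $N$ is congruent to $0$ or $1$ modulo $d$. So all the sums $\delta_2+\dots+\delta_N$ vanish, and hence so does each $\delta_n$.

Suppose now that $F$ is totally real. Then $L/F$ is a CM quadratic extension; let $\chi$ be its character. For even $n$, the assertion is Wiles's theorem \cite[Theorem 1.6]{Wi} combined with \eqref{eq:QL}. For odd $n$, we have $\zeta_L^*(1-n)=\zeta_F^*(1-n)\,L(\chi,1-n)$, and the regulators of $L$ and $F$ agree up to a power of $2$. The $\K$-groups of $\Ocal$, tensored with $\Z_p$, are the plus parts of those of $\Ocal_L$. Wiles's main conjecture (see \cite{Ko}) gives
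\[
\ord_pL(\chi,1-n)=\ord_p\frac{\#(\K_{2n-2}(\Ocal_L)\otimes\Z_p)^-}{\#(\K_{2n-1}(\Ocal_L)\otimes\Z_p)^-}.
\]
So $\delta_n$ is the same for $F$ and for $L$. It vanishes for $L$ by the first case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Here $d=p-1$. Parts (1) and (2) are case (b) of the Main Theorem, with $N=2$ and $N=p-1$ respectively. If $p$ is inert, then (a) holds. Part (3) follows by subtracting the equality for $N=n-1$ from the equality for $N=n$.
\end{proof}

\end{document}
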